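# Topological rigidity of space-filling SLE and nested conformal loop ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Space-filling $\mathrm{SLE}_\kappa$, $\kappa>4$, is a conformally invariant random Peano curve. For $\kappa<8$ it explores the nested conformal loop ensemble $\mathrm{CLE}_\kappa$. We show that both objects are determined by their topology: outside a null set of samples, every homeomorphism that carries one sample to another is conformal or anticonformal. Thus the self-intersection pattern of the curve determines $\kappa$ and the conformal embedding, without any information about lengths or areas. For nested CLE the result holds for $4<\kappa<8$ and fails for $\kappa\le4$.

## 1. Introduction

Nested $\mathrm{CLE}_\kappa$, $8/3<\kappa<8$, is a conformally invariant random family of loops in which almost every point is encircled infinitely many times [She09, SW12]. For $\kappa>4$ the loops touch themselves and one another. In this range they describe the interfaces of critical percolation [CN06] and of critical FK models [OAI26]. A single curve, space-filling $\mathrm{SLE}_\kappa$, runs through all of the loops [MS17]. This curve exists for every $\kappa>4$. For $\kappa\ge8$ its chordal version is ordinary $\mathrm{SLE}_\kappa$, and for $\kappa=8$ it is the limit of the Peano curve of the uniform spanning tree [LSW04].

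Suppose that we are shown one of these objects after the plane has been distorted by an unknown homeomorphism. Can the distortion be undone? Yearwood [Yea22] proved that for $\kappa>4$ two independent $\mathrm{SLE}_\kappa$ curves are almost surely not homeomorphic, so the topology carries some information. We prove that for space-filling SLE and nested CLE it carries all of it.

The reconstruction theorems known to us start from more than topology. Duplantier, Miller and Sheffield [DMS21] recover the curve from its quantum boundary lengths, as functions of quantum area, and [GMS21] makes this explicit. Holden and Sun [HS18] use Euclidean lengths and areas. Borga and Gwynne [BG23] recover a pair of curves from a permuton, which records quantum areas. McEnteggart, Miller and Qian [MMQ21] prove uniqueness for SLE weldings, where the homeomorphism is assumed conformal off the curve.

Let $D$ be $\mathbb C$ or the unit disk $\mathbb D$, and write $|\cdot|$ for Lebesgue measure on the line or the plane. A *filling curve* of $D$ is a proper continuous surjection $\eta:I\to\overline D$ such that
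$$|\eta([s,t])|=t-s\qquad\text{for all }s\le t\text{ in }I.$$
Here $I=\mathbb R$ if $D=\mathbb C$. If $D=\mathbb D$, then $I=[0,\pi]$ and the curve starts and ends on $\partial\mathbb D$. A homeomorphism $\varphi$ of $\overline D$ *carries* $\eta$ to $\tilde\eta$ if
$$\varphi\circ\eta=\tilde\eta\circ\sigma \tag{1.1}$$
for some homeomorphism $\sigma$ of $I$, increasing or decreasing.

We consider three versions of space-filling SLE: the whole-plane curve from $\infty$ to $\infty$, the chordal curve in $\mathbb D$, and the loop in $\mathbb D$ rooted at $1$.

**Theorem 1.1.** *Fix one of the three versions. For each $\kappa>4$ there is a set $\mathcal G_\kappa$ of filling curves, of full measure for space-filling $\mathrm{SLE}_\kappa$, with the following property. If $\eta\in\mathcal G_\kappa$, $\tilde\eta\in\mathcal G_{\tilde\kappa}$, and a homeomorphism $\varphi$ carries $\eta$ to $\tilde\eta$, then $\varphi$ is conformal or anticonformal in $D$, and $\kappa=\tilde\kappa$.*

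No regularity is assumed of $\varphi$, and the two samples may be coupled in any way. The sets $\mathcal G_\kappa$ are explicit; see Definition 4.1 and Section 6.

For a curve $\eta$, let $R_\eta=\{(s,t):\eta(s)=\eta(t)\}$. By a *similarity* we mean a map $z\mapsto az+b$ or $z\mapsto a\bar z+b$ with $a\ne0$.

**Corollary 1.2.** *Let $\eta$ be a whole-plane space-filling $\mathrm{SLE}_\kappa$, reparametrized by an arbitrary random homeomorphism of $\mathbb R$. Then $R_\eta$ almost surely determines $\eta$ up to a similarity.*

When time is quantum area, the boundary length processes of [DMS21] determine $R_\eta$. The corollary therefore reproves, up to reflection, their theorem that the mated trees determine the embedded curve and area measure. It applies equally to every other way of measuring time.

We regard CLE loops as closed curves, up to reparametrization and reversal.

**Theorem 1.3.** *For each $\kappa\in(4,8)$ there are sets $\mathcal H_\kappa^{\mathbb D}$ and $\mathcal H_\kappa^{\mathbb C}$ of full measure for nested $\mathrm{CLE}_\kappa$ in the disk and in the full plane, with the following properties.*

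1. *Let $\Gamma\in\mathcal H^{\mathbb D}_\kappa$ and $\tilde\Gamma\in\mathcal H^{\mathbb D}_{\tilde\kappa}$. Every homeomorphism $\varphi$ of $\overline{\mathbb D}$ with $\varphi(1)=1$ and $\varphi(\Gamma)=\tilde\Gamma$ is conformal or anticonformal.*
2. *Let $\Gamma\in\mathcal H^{\mathbb C}_\kappa$ and $\tilde\Gamma\in\mathcal H^{\mathbb C}_{\tilde\kappa}$. Every homeomorphism $\varphi$ of $\mathbb C$ with $\varphi(\Gamma)=\tilde\Gamma$ is a similarity.*

*In both cases, if such a $\varphi$ exists then $\kappa=\tilde\kappa$.*

The case $\kappa=6$ says that the scaling limit of critical percolation, viewed as a topological object, remembers the Euclidean geometry of the lattice. The range of $\kappa$ is sharp: for $\kappa\le4$, any two nested CLEs in the disk are homeomorphic (Proposition 7.3).

One ingredient of our proof parallels the idea behind the construction of the CLE nesting field by Miller, Watson and Wilson [MWW15]. Zooming in at a point produces a Markov chain across scales, and this chain forgets its past exponentially fast. Their chain is the sequence of nested loops. We need to control *every* point, including points of the gasket, which no loop surrounds. Our chain runs on concentric circles, using the Gaussian free field that generates the curve.

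Forgetting has two consequences. At every time, the curve has its typical size at most scales. At almost every time, its directions of travel are equidistributed. The first fact makes $\varphi$ quasiconformal and the second makes it conformal. This two-step scheme goes back to Mostow [Mos68].

The difficulty is in the first step. Segments of SLE do not have bounded eccentricity, and the curve has infinite $2$-variation [HY22]. Moreover, $\varphi$ could a priori send the good scales of $\eta$ to bad scales of $\tilde\eta$. We overcome this by measuring time with a weighted *sum* of the areas swept out by the two curves. With this clock, two sets of good scales of density greater than $1/2$ must meet, and the covering argument takes place on the time axis.

The rest of the first step is the classical length–area method. That control along a sequence of scales can force quasiconformality is due to Heinonen and Koskela [HK95]; see also [Nta24]. Good annuli at most scales are used for SLE removability in [KMS23], and area lower bounds for segments of space-filling SLE appear in [GHM20].

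### Outline

Section 2 collects the facts about space-filling SLE that we quote. We prove the forgetting estimates in Section 3 and apply them to the curve in Section 4. Section 5 reviews quasiconformal maps and gives a criterion for quasiconformality. Theorem 1.1 and Corollary 1.2 are proved in Section 6, and Theorem 1.3 in Section 7. Section 8 lists some open questions.

## 2. Basic SLE facts

We first note that filling curves preserve measure.

**Lemma 2.1.** *Let $\eta$ be a filling curve of $D$. Then $|\eta(E)|\le|E|$ for all $E\subset I$, in the sense of outer measure, and $|\eta^{-1}(A)|=|A|$ for all Borel $A\subset\overline D$.*

*Proof.* The inequality follows by covering $E$ with intervals. For a compact interval $J\subset I$, it gives
$$|J\cap\eta^{-1}(A)|\ge|\eta(J)\cap A|,\qquad |J\setminus\eta^{-1}(A)|\ge|\eta(J)\setminus A|.$$
The left sides add up to $|J|$, and so do the right sides. Hence both are equalities. Now let $J\uparrow I$. ∎

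Fix $\kappa>4$ and put $\chi=\sqrt\kappa/2-2/\sqrt\kappa$. Space-filling SLE is constructed in [MS17, §§1.2.3 and 4.3] from a Gaussian free field $h$. In the whole-plane case $h$ is the whole-plane field modulo $2\pi\chi$. In the other two cases it is a field in $\mathbb D$ with suitable boundary data. Two flow lines of $h$ start from each rational point, and the way these lines merge orders the points. The curve visits the points in this order.

For an open set $V$, the *excursions of $\eta$ in $V$* are the restrictions of $\eta$ to the components of $\eta^{-1}(V)$, up to a shift of time. The next proposition is known.

**Proposition 2.2.** *Let $\eta$ be one of the three versions of space-filling $\mathrm{SLE}_\kappa$, parametrized by area.*

1. *Almost surely, $\eta$ is a filling curve and is determined by $h$, up to a shift of time. A fixed $z\in D$ is almost surely visited at exactly one time $\tau_z$. The points of $D$ visited both before and after $\tau_z$ form a set of Hausdorff dimension $1+2/\kappa$.*
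2. *In the whole-plane case, the map $h\mapsto\eta$ commutes with translations and dilations. The law of $\eta$, up to time change, is also invariant under rotations.*
3. *Let $V\Subset V'\Subset D$ be open. The collection of excursions of $\eta$ in $V$ is almost surely a function of $h|_{V'}$ modulo $2\pi\chi$, and this function is the same for the three versions.*
4. *Let $V'\Subset\mathbb D$ be a disk. For the two versions in $\mathbb D$, the law of $h|_{V'}$ modulo $2\pi\chi$ is absolutely continuous with respect to its law in the whole-plane case.*

These statements come from [MS17], together with [Bef08] for the dimension of flow lines. Part 3 is stated for the whole-plane curve in [GMS19, §2]. It holds for all three versions for the same reason. For rational $z$ and $w$, the segment of $\eta$ between $\tau_z$ and $\tau_w$ is enclosed by the four flow lines from $z$ and $w$, run until they merge. Flow lines stopped on leaving $V'$ are functions of $h|_{V'}$, and the segments contained in $V'$ determine the excursions in $V$.

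## 3. Forgetting estimates

In this section $h$ is the whole-plane field modulo $2\pi\chi$. Fix $z\in\mathbb C$ and expand $h$ on circles around $z$:
$$h(z+e^{-s+i\theta})=B_s+\sum_{n\ge1}\big(A_s^n\cos n\theta+\hat A^n_s\sin n\theta\big),\qquad s\in\mathbb R .$$
The process $B$ is a stationary Brownian motion on $\mathbb R/2\pi\chi\mathbb Z$. The processes $A^n$ and $\hat A^n$ are stationary Ornstein–Uhlenbeck processes with covariance $n^{-1}e^{-n|s-s'|}$. All of these processes are independent.

Thus $X_s=(B_s,(A^n_s,\hat A^n_s)_{n\ge1})$ is a stationary Markov process. Let $P_T$ be its semigroup. The restriction of $h$ to an annulus centered at $z$ is determined by $X$ on the corresponding interval. Shifting $X$ amounts to dilating $h$ about $z$.

Near-independence of the free field across concentric annuli is well known [MQ20, GM20]. We give a short proof of a version that accommodates the additive constant. The argument is that of the checkerboard estimates in [GRS75].

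**Lemma 3.1.** *The process $X$ is ergodic under shifts. There is also a constant $C=C(\chi)$ with the following property. Let $[a_k,b_k]$, $1\le k\le n$, be intervals with $a_{k+1}\ge b_k+1$, and let $F_k$ be an event determined by $X|_{[a_k,b_k]}$. Then*
$$\mathbb P[F_1\cap\dots\cap F_n]\le\prod_{k=1}^n C\,\mathbb P[F_k]^{1/4}. \tag{3.1}$$

*Proof.* The semigroup is the tensor product of the heat semigroup on a circle and an Ornstein–Uhlenbeck semigroup whose rates are at least $1$. Both have a spectral gap. Hence $X$ is exponentially mixing, and in particular ergodic.

Since $e^{-1}<3^{-1/2}$, Nelson's theorem [Nel73] shows that the Ornstein–Uhlenbeck factor of $P_1$ is a contraction from $L^2$ to $L^4$. The heat kernel on the circle at time $1$ is bounded by some $C\ge1$. By Minkowski's inequality,
$$\|P_Tg\|_4\le C\|g\|_2 \tag{3.2}$$
for $T=1$. The same bound holds for $T\ge1$, because $P_{T-1}$ is a contraction on $L^2$.

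Let $g_k(x)=\mathbb P[F_k\cap\dots\cap F_n\mid X_{a_k}=x]$. For $k<n$ and $T=a_{k+1}-b_k$, the Markov property gives
$$g_k(X_{a_k})=\mathbb E\big[\mathbf 1_{F_k}\,(P_Tg_{k+1})(X_{b_k})\mid X_{a_k}\big].$$
By Jensen's inequality, Hölder's inequality and (3.2),
$$\|g_k\|_2\le\mathbb P[F_k]^{1/4}\,\|P_Tg_{k+1}\|_4\le C\,\mathbb P[F_k]^{1/4}\,\|g_{k+1}\|_2 .$$
Also $\|g_n\|_2\le\mathbb P[F_n]^{1/4}$, and the left side of (3.1) is at most $\|g_1\|_2$. ∎

## 4. Regularity of space-filling SLE

Call $t$ an *interior time* of a filling curve $\eta$ if $\eta(t)\in D$. For such $t$ and $K>0$, define the set of good scales
$$S_t(\eta,K)=\big\{s>0:\ \operatorname{diam}\eta([t-e^{-2s},t+e^{-2s}]\cap I)\le Ke^{-s}\big\}.$$
The lower density of a set $S\subset(0,\infty)$ is $\liminf_{T\to\infty}|S\cap[0,T]|/T$.

We also record the direction of travel
$$Y_\eta(t,u)=\frac{\eta(t+u)-\eta(t)}{|\eta(t+u)-\eta(t)|},$$
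which by Lemma 2.1 is defined for almost every small $u$. For a bounded measurable function $g$ defined near $0$, let
$$\mathcal M[g]=\lim_{\varepsilon\to0}\frac1{2\log(1/\varepsilon)}\int_{\varepsilon<|u|<u_0}g(u)\,\frac{du}{|u|}$$
when the limit exists. It does not depend on the small number $u_0$.

**Definition 4.1.** A filling curve $\eta$ is *regular* if the following two conditions hold.

**(R1)** There is a constant $K$ such that $S_t(\eta,K)$ has lower density greater than $1/2$ for **every** interior time $t$.

**(R2)** For almost every $t$, every continuous function $f$ on the unit circle satisfies
$$\mathcal M\big[f(Y_\eta(t,\cdot))\big]=\frac1{2\pi}\int_0^{2\pi}f(e^{i\theta})\,d\theta .$$

**Theorem 4.2.** *For every $\kappa>4$, each of the three versions of space-filling $\mathrm{SLE}_\kappa$ is almost surely regular.*

We prove the two conditions for the whole-plane curve and then transfer them.

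**Lemma 4.3.** *The whole-plane curve almost surely satisfies (R1), with a deterministic constant $K=K(\kappa)$.*

*Proof.* Let $\varepsilon\in(0,1)$. Let $F(z,r)$ be the event that some segment of $\eta$ of duration at most $\varepsilon r^2$ lies in $\{w:r\le|w-z|\le2r\}$ and joins the two boundary circles.

By Proposition 2.2(3), this event is determined by $h$ on $\{r/2<|w-z|<3r\}$. By Proposition 2.2(2), its probability $p(\varepsilon)$ does not depend on $z$ or $r$. The curve is proper and continuous, so it is uniformly continuous on the compact set of times that it spends in $\overline{B(z,2r)}$. Hence $p(\varepsilon)\to0$ as $\varepsilon\to0$.

Put $r_k=e^{-3k}$. The event $F(z,r_k)$ is determined by $X$ on $[3k-\log3,\,3k+\log2]$. Consecutive intervals are separated by $3-\log6>1$, so Lemma 3.1 applies. Choose $\varepsilon$ so small that $q=Cp(\varepsilon)^{1/4}$ satisfies $2q^{1/4}\le e^{-7}$. Summing (3.1) over subsets of $\{1,\dots,n\}$, we obtain
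$$\mathbb P\big[F(z,r_k)\text{ occurs for at least }n/4\text{ values of }k\le n\big]\le2^nq^{n/4}\le e^{-7n}. \tag{4.1}$$

A bounded set contains $O(e^{6n})$ points of $r_n\mathbb Z^2$. By the Borel–Cantelli lemma, the following therefore holds almost surely. For every bounded set and all large $n$, the event in (4.1) fails for every $z\in r_n\mathbb Z^2$ in that set.

Now take any time $t$ and any large $n$. Choose $z\in r_n\mathbb Z^2$ with $|z-\eta(t)|<r_n$. For at least $3n/4$ values of $k\le n$, the event $F(z,r_k)$ does not occur.

For each such $k$ we have $\eta(t)\in B(z,r_k)$. To leave $B(z,2r_k)$, forwards or backwards in time, the curve must cross the annulus, and this takes longer than $\varepsilon r_k^2$. Therefore
$$\operatorname{diam}\eta([t-\varepsilon r_k^2,\,t+\varepsilon r_k^2])\le4r_k .$$
Put $s_0=\frac12\log(1/\varepsilon)$ and $K=4e^{3}\varepsilon^{-1/2}$. The last bound shows that $S_t(\eta,K)$ contains $[3k+s_0,\,3k+3+s_0]$. Thus $S_t(\eta,K)$ has lower density at least $3/4$. ∎

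**Lemma 4.4.** *The whole-plane curve almost surely satisfies (R2).*

*Proof.* Fix $z$ and let $Y^\pm_s=Y_\eta(\tau_z,\pm e^{-2s})$. These variables are well defined because $z$ is visited only once. By Proposition 2.2(2), $Y^\pm_s$ is a fixed function of the shift of $X$ by $s$, and its law is uniform on the circle.

Lemma 3.1 and Birkhoff's theorem give, almost surely,
$$\frac1T\int_0^Tf(Y^\pm_s)\,ds\ \longrightarrow\ \frac1{2\pi}\int_0^{2\pi}f(e^{i\theta})\,d\theta .$$
This holds simultaneously for a countable dense set of continuous $f$, and hence for all of them. Substituting $|u|=e^{-2s}$ gives the identity in (R2) at $t=\tau_z$.

By Fubini's theorem, almost surely this holds for almost every $z$. By Lemma 2.1 it then holds for almost every $t$. ∎

*Proof of Theorem 4.2.* The whole-plane case is Lemmas 4.3 and 4.4. For the other versions, let $V\Subset V'\Subset\mathbb D$ be disks. At a time $t$ with $\eta(t)\in V$, both conditions depend only on the excursion in $V$ that contains $t$. By Proposition 2.2(3) and (4), they almost surely hold at every such time for (R1), and at almost every such time for (R2). The constant $K$ is the one from Lemma 4.3. Now cover $\mathbb D$ by countably many disks $V$. ∎

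## 5. Properties of quasiconformal maps

We recall the facts that we need; see [AIM09, Chapter 3]. Let $\varphi$ be a homeomorphism between planar domains. We allow quasiconformal maps to reverse orientation.

**(Q1)** If $\varphi\in W^{1,1}_{\rm loc}$, then $\varphi$ is differentiable almost everywhere (Gehring–Lehto). At a point of differentiability, $|\varphi(B(z,r))|/|B(z,r)|\to|J_\varphi(z)|$ as $r\to0$, where $J_\varphi$ is the Jacobian. In particular, $J_\varphi$ is locally integrable.

**(Q2)** If $\varphi\in W^{1,2}_{\rm loc}$ and $\|D\varphi\|^2\le H|J_\varphi|$ almost everywhere for some constant $H$, then $\varphi$ is quasiconformal. In that case $\varphi$ and $\varphi^{-1}$ preserve null sets, and $J_\varphi\ne0$ almost everywhere.

**(Q3)** If $\varphi$ is quasiconformal and $D\varphi$ is a similarity almost everywhere, then $\varphi$ is conformal or anticonformal.

For a closed axis-parallel rectangle $Q$, let $L_y$ denote its horizontal cross-section at height $y$.

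**Lemma 5.1.** *Let $\varphi$ be a homeomorphism of $D$. Suppose that, for some constant $M$, every closed axis-parallel rectangle $Q\subset D$ satisfies*
$$\int\operatorname{diam}\varphi(L_y)\,dy\le M\sqrt{|Q|\,|\varphi(Q)|}, \tag{5.1}$$
*and that the same bound holds for vertical cross-sections. Then $\varphi$ is quasiconformal.*

*Proof.* Let $V\Subset D$ be open, and let $\psi\in C_c^\infty(V)$ satisfy $|\psi|\le1$. Consider the closed squares $q$ of a grid of mesh $\delta$ that meet the support of $\psi$. For small $\delta$, the rectangles $Q_q=q\cup(q+\delta)$ lie in $V$. Each point belongs to at most six of them. By (5.1),
$$\frac1\delta\int_q|\varphi(z+\delta)-\varphi(z)|\,dz\le M\sqrt{|Q_q|\,|\varphi(Q_q)|}.$$
Sum over $q$, apply the Cauchy–Schwarz inequality, and let $\delta\to0$. This gives
$$\Big|\int\varphi\,\partial_x\psi\Big|\le6M\sqrt{|V|\,|\varphi(V)|}. \tag{5.2}$$

Hence $\partial_x\varphi$ is a measure, and its total variation on $V$ is at most the right side of (5.2). A compact null set has neighborhoods $V$ with $|V|\to0$ and $|\varphi(V)|$ bounded. So this measure is absolutely continuous. The same holds for $\partial_y\varphi$, and therefore $\varphi\in W^{1,1}_{\rm loc}$.

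Apply (5.2) to shrinking disks. By Lebesgue differentiation and (Q1),
$$|\partial_x\varphi|^2\le36M^2|J_\varphi|\quad\text{almost everywhere},$$
and likewise for $\partial_y\varphi$. Since $J_\varphi$ is locally integrable, $\varphi\in W^{1,2}_{\rm loc}$, and (Q2) applies. ∎

## 6. Rigidity of regular curves

The main result of this section is deterministic.

**Theorem 6.1.** *Let $\eta$ and $\tilde\eta$ be filling curves of $D$, and let $\varphi$ carry $\eta$ to $\tilde\eta$. If both curves satisfy (R1), then $\varphi$ is quasiconformal in $D$. If both are regular, then $\varphi$ is conformal or anticonformal.*

Throughout the proof, $\sigma$ is the time change in (1.1). For Borel $A\subset D$ we have $\sigma(\eta^{-1}(A))=\tilde\eta^{-1}(\varphi(A))$. Lemma 2.1 therefore gives
$$|\eta^{-1}(A)|=|A|,\qquad|\sigma(\eta^{-1}(A))|=|\varphi(A)|. \tag{6.1}$$

For $\lambda>0$, define a measure on $I$ by
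$$m_\lambda(E)=|E|+\lambda|\sigma(E)|.$$
It has no atoms and has full support. The next lemma finds scales that are good for both curves.

**Lemma 6.2.** *Suppose that $\eta$ and $\tilde\eta$ satisfy (R1) with constants $K$ and $\tilde K$. For every $\lambda>0$, every interior time $t$ of $\eta$ lies in the interior of arbitrarily short closed intervals $J$ such that*
$$\operatorname{diam}\eta(J)\cdot\operatorname{diam}\varphi(\eta(J))\le\frac{K\tilde K}{2\sqrt\lambda}\,m_\lambda(J). \tag{6.2}$$

*Proof.* The sets $S_t(\eta,K)$ and $S_{\sigma(t)}(\tilde\eta,\tilde K)$ have lower density greater than $1/2$, and lower density is unchanged by translation. So there are arbitrarily large $s$ with
$$s\in S_t(\eta,K)\qquad\text{and}\qquad s+\tfrac12\log\lambda\in S_{\sigma(t)}(\tilde\eta,\tilde K).$$
Put $a=e^{-2s}$. Let $J$ be the interval that has $m_\lambda$-mass $a$ on each side of $t$. By the definition of $m_\lambda$,
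$$J\subset[t-a,\,t+a],\qquad\sigma(J)\subset[\sigma(t)-a/\lambda,\ \sigma(t)+a/\lambda].$$
Hence $\operatorname{diam}\eta(J)\le K\sqrt a$. Also $\varphi(\eta(J))=\tilde\eta(\sigma(J))$ has diameter at most $\tilde K\sqrt{a/\lambda}$. Since $m_\lambda(J)=2a$, we obtain (6.2). ∎

**Lemma 6.3.** *Under the same hypotheses, $\varphi$ is quasiconformal.*

*Proof.* Let $Q\subset D$ be a closed axis-parallel rectangle. Let $V$ be open with $Q\subset V\Subset D$, and let $\lambda>0$.

The set $\eta^{-1}(Q)$ is compact and consists of interior times. By Lemma 6.2, it is covered by the interiors of finitely many intervals $J_i\subset\eta^{-1}(V)$ that satisfy (6.2). Pass to a minimal subcover. Among three open intervals with a common point, one is contained in the union of the other two. So no time lies in the interiors of more than two of the $J_i$.

Write $C_i=\eta(J_i)$. By (6.1) and (6.2),
$$\sum_i\operatorname{diam}C_i\cdot\operatorname{diam}\varphi(C_i)\le\frac{K\tilde K}{\sqrt\lambda}\,m_\lambda(\eta^{-1}(V))=\frac{K\tilde K}{\sqrt\lambda}\big(|V|+\lambda|\varphi(V)|\big). \tag{6.3}$$

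The compact sets $C_i$ cover $Q$. The connected set $\varphi(L_y)$ is thus covered by the finitely many compact sets $\varphi(C_i)$ for which $C_i$ meets $L_y$. It follows that
$$\operatorname{diam}\varphi(L_y)\le\sum_i\mathbf 1\{C_i\cap L_y\ne\varnothing\}\,\operatorname{diam}\varphi(C_i).$$
The heights $y$ for which $C_i$ meets $L_y$ form a set of measure at most $\operatorname{diam}C_i$. So $\int\operatorname{diam}\varphi(L_y)\,dy$ is bounded by the right side of (6.3).

Let $V$ decrease to $Q$, and choose $\lambda=|Q|/|\varphi(Q)|$. We obtain (5.1) with $M=2K\tilde K$. Vertical cross-sections are treated in the same way, and Lemma 5.1 completes the proof. ∎

*Proof of Theorem 6.1.* The first assertion is Lemma 6.3. Suppose now that both curves are regular.

We first check that $\sigma$ and $\sigma^{-1}$ preserve null sets. If $E\subset I$ is null, then $\eta(E)$ is null by Lemma 2.1. So $\varphi(\eta(E))$ is null, by (Q2) and because $|\partial D|=0$. Since
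$$\sigma(E)\subset\tilde\eta^{-1}\big(\varphi(\eta(E))\big),$$
the set $\sigma(E)$ is null as well. The same argument applies to $\sigma^{-1}$. Thus $\sigma$ is locally absolutely continuous and $\sigma'\ne0$ almost everywhere.

Almost every time $t$ consequently has all of the following properties:

- $\varphi$ is differentiable at $\eta(t)$, with invertible derivative $A$;
- $t$ is a Lebesgue point of $\sigma'$, and $b=|\sigma'(t)|>0$;
- the identity in (R2) holds for $\eta$ at $t$ and for $\tilde\eta$ at $\sigma(t)$.

Fix such a $t$ and put $v(u)=\sigma(t+u)-\sigma(t)$. Then $|v(u)|=(b+o(1))|u|$ as $u\to0$. Because $t$ is a Lebesgue point,
$$\int_{r<|u|<2r}\left|\frac{|\sigma'(t+u)|}{|v(u)|}-\frac1{|u|}\right|du\ \longrightarrow\ 0\qquad\text{as }r\to0 .$$
Change variables from $v$ to $u$ in the definition of $\mathcal M$. By the last display, replacing $dv/|v|$ by $du/|u|$ changes the integral by $o(\log(1/\varepsilon))$. The change in the endpoints contributes $O(1)$. Hence
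$$\mathcal M[g\circ v]=\mathcal M[g] \tag{6.4}$$
for every bounded measurable $g$ for which the right side exists.

Define $\hat A(y)=Ay/|Ay|$ on the unit circle. By (1.1) and differentiability,
$$Y_{\tilde\eta}(\sigma(t),v(u))=\hat A\big(Y_\eta(t,u)\big)+o(1)\qquad\text{as }u\to0 .$$
Let $f$ be continuous on the circle. Apply (6.4) to $g=f(Y_{\tilde\eta}(\sigma(t),\cdot))$ and use (R2) for both curves. We find that $f\circ\hat A$ and $f$ have the same mean. So $\hat A$ preserves arc length.

The angular derivative of $\hat A$ at $y$ has absolute value $|\det A|/|Ay|^2$. Therefore $|Ay|$ is constant on the circle, and $A$ is a similarity.

The excluded times form a null set, whose image under $\eta$ is null. Thus $D\varphi$ is a similarity almost everywhere, and (Q3) applies. ∎

*Proof of Theorem 1.1.* Let $\mathcal G_\kappa$ be the set of regular filling curves with the following additional property: for almost every $t$, the points of $D$ visited both before and after $t$ form a set of dimension $1+2/\kappa$. This set has full measure by Theorem 4.2, Proposition 2.2(1), Fubini's theorem and Lemma 2.1.

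If $\varphi$ carries $\eta\in\mathcal G_\kappa$ to $\tilde\eta\in\mathcal G_{\tilde\kappa}$, then $\varphi$ is conformal or anticonformal by Theorem 6.1. In particular it preserves Hausdorff dimension. We have seen that $\sigma$ and $\sigma^{-1}$ preserve null sets. Hence $1+2/\kappa=1+2/\tilde\kappa$. ∎

*Proof of Corollary 1.2.* Let $\eta_1$ and $\eta_2$ be conditionally independent copies of $\eta$ given $R_\eta$. Both are proper continuous surjections from $\mathbb R$ onto $\mathbb C$, so both are quotient maps. They identify the same pairs of times. Hence $\eta_2=\varphi\circ\eta_1$ for a homeomorphism $\varphi$ of $\mathbb C$.

After reparametrization by area, both curves almost surely belong to $\mathcal G_\kappa$. By Theorem 1.1, $\varphi$ is a similarity. So the conditional law of $\eta$ given $R_\eta$ is almost surely concentrated on one similarity class. ∎

## 7. Nested loops

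In this section we prove Theorem 1.3. Let $\kappa\in(4,8)$, and let $\Gamma$ be a nested $\mathrm{CLE}_\kappa$ in $\mathbb D$. We recall how the space-filling loop is read off from $\Gamma$.

The construction is recursive. It applies to a Jordan domain $V$ with a root $x\in\partial V$ and an orientation, starting from $\mathbb D$ with root $1$ and the usual orientation.

1. Orient the outermost loops in $V$ clockwise, and take $y\in\partial V\setminus\{x\}$. Each outermost loop that meets the counterclockwise arc from $x$ to $y$ has a first and a last point on that arc. These two points span a boundary interval. Keep the loops whose intervals are maximal under inclusion, and concatenate their arcs from first point to last point. This gives a path from $x$ to $y$.
2. As $y$ varies, these paths form a tree that covers the outermost loops touching $\partial V$. Call the complementary components of these loops *rooms*. Root each room at the point where the tree closes it off.
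3. Order the rooms as follows. When a branch of the tree separates two rooms, it is tracing a loop, and that loop continues on the side of one of them. The room on the other side comes first.
4. Repeat the construction in every room, reversing the orientation if the room lies inside one of the loops just traced.

The rooms of all depths are pairwise nested or disjoint, and any two disjoint rooms are ordered. The next proposition is the standard correspondence between CLE, branching $\mathrm{SLE}_\kappa(\kappa-6)$ and space-filling SLE. See [She09, §§4–5], whose hypotheses are verified in [MS16a, MS16b], and [MS17, §4.3]. There is an account of the ordering in [AHPS23, §2].

**Proposition 7.1.** *Almost surely the construction is well defined, and the rooms containing almost every point shrink to that point. There is a space-filling $\mathrm{SLE}_\kappa$ loop $\eta$, rooted at $1$ and determined by $\Gamma$, that fills the closure of each room $W$ during a single time interval $I_W$. Disjoint rooms are filled in the order above.*

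**Lemma 7.2.** *Suppose that $(\Gamma,\eta)$ and $(\tilde\Gamma,\tilde\eta)$ satisfy the conclusions of Proposition 7.1. Let $\varphi$ be an orientation-preserving homeomorphism of $\overline{\mathbb D}$ with $\varphi(1)=1$ and $\varphi(\Gamma)=\tilde\Gamma$. Then $\varphi$ carries $\eta$ to $\tilde\eta$.*

*Proof.* Steps 1–4 refer only to winding numbers, incidences, and order along curves. So $W\mapsto\varphi(W)$ is a bijection between the two families of rooms, and it preserves inclusion and order.

For either curve, every nondegenerate time interval contains the interval of some room. Indeed, by Lemma 2.1 it has an interior point $t$ such that $\eta(t)$ is visited only once and the rooms containing $\eta(t)$ shrink to that point. The intervals of these rooms contain $t$, and their lengths tend to $0$.

Define
$$\sigma(t)=\sup\{\max\tilde I_{\varphi(W)}:\ \max I_W\le t\},\qquad\sup\varnothing=0 .$$
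Since order is preserved,
$$I_W\subset[s,t]\quad\Longrightarrow\quad\tilde I_{\varphi(W)}\subset[\sigma(s),\sigma(t)]. \tag{7.1}$$
It follows that $\sigma$ is strictly increasing, with $\sigma(0)=0$ and $\sigma(\pi)=\pi$.

Suppose that $\sigma$ jumps at $t$. The interior of the gap contains some $\tilde I_{\varphi(W)}$. Choose a room $W'\subset W$ with $t\notin I_{W'}$. By (7.1), the interval $\tilde I_{\varphi(W')}$ lies outside the interior of the gap. But it is contained in $\tilde I_{\varphi(W)}$, a contradiction. So $\sigma$ is a homeomorphism.

Finally, given $t$, choose rooms $W_n$ with $I_{W_n}\to\{t\}$. By (7.1), $\tilde I_{\varphi(W_n)}\to\{\sigma(t)\}$. Continuity gives $\varphi(\eta(t))=\tilde\eta(\sigma(t))$. ∎

*Proof of Theorem 1.3.* Let $\mathcal H^{\mathbb D}_\kappa$ consist of those $\Gamma$ such that both $\Gamma$ and its complex conjugate satisfy Proposition 7.1 with a curve in $\mathcal G_\kappa$. This set has full measure, since the law of CLE is invariant under reflection.

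In part 1 we may assume that $\varphi$ preserves orientation, by composing it with conjugation if necessary. Lemma 7.2 and Theorem 1.1 then give the result.

For part 2, let $\Gamma$ be the full-plane $\mathrm{CLE}_\kappa$ constructed in [MWW15, Theorem A.1]; see also [GMQ21]. Consider the pairs $(\mathcal L,U)$, where $\mathcal L\in\Gamma$ and $U$ is a complementary component of $\mathcal L$ around which it winds. These components are Jordan domains, and those containing a fixed point exhaust $\mathbb C$.

We use the renewal property of $\Gamma$. Fix $z$, an integer $n$ and $j\ge0$. Stop at the first component around $z$ with conformal radius at most $e^n$, and continue for $j$ more generations. Given the resulting pair $(\mathcal L,U)$ and the loops outside it, the loops in $U$ form a nested $\mathrm{CLE}_\kappa$. Every pair $(\mathcal L,U)$ arises in this way for some rational $z$ and some $n$ and $j$.

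Let $Z(\mathcal L,U)\subset\partial U$ be the set of endpoints of the excursions of $\mathcal L$ away from $\partial U$. It is countable and nonempty, and it does not depend on the loops inside $U$.

Define $\mathcal H^{\mathbb C}_\kappa$ by requiring the properties of components just stated, together with the following one. For every $(\mathcal L,U)$ and every $x\in Z(\mathcal L,U)$, some conformal map $g:U\to\mathbb D$ with $g(x)=1$ sends the loops in $U$ to an element of $\mathcal H^{\mathbb D}_\kappa$. This is a countable family of almost sure events, so $\mathcal H^{\mathbb C}_\kappa$ has full measure.

Suppose that $\varphi(\Gamma)=\tilde\Gamma$, and fix $(\mathcal L,U)$ and $x\in Z(\mathcal L,U)$. Then $(\varphi(\mathcal L),\varphi(U))$ is a pair for $\tilde\Gamma$, and $\varphi(x)\in Z(\varphi(\mathcal L),\varphi(U))$. Let $g$ and $\tilde g$ be the corresponding conformal maps. By Carathéodory's theorem they extend to homeomorphisms of the closures.

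Part 1 applies to $\tilde g\circ\varphi\circ g^{-1}$. So $\kappa=\tilde\kappa$, and $\varphi$ is conformal or anticonformal on $U$. The sets $U$ exhaust the plane, so $\varphi$ is a similarity. ∎

For contrast we record a consequence of Whyburn's theorem [Why58].

**Proposition 7.3.** *Let $\Gamma$ and $\tilde\Gamma$ be nested CLEs in $\mathbb D$ with parameters in $(8/3,4]$, coupled in any way. Almost surely there is a homeomorphism of $\overline{\mathbb D}$ that fixes $\partial\mathbb D$ pointwise and maps $\Gamma$ to $\tilde\Gamma$.*

*Proof.* The loops are disjoint Jordan curves in $\mathbb D$. Only finitely many have diameter greater than any given $\varepsilon>0$, and the interiors of the outermost loops are dense [SW12]. By Whyburn's theorem, any homeomorphism between the outer circles of two such carpets extends to a homeomorphism of the carpets that matches their holes.

Start with the identity on $\partial\mathbb D$ and apply this theorem through the first $n$ generations. Extend over the remaining disks by the Schoenflies theorem, and call the resulting homeomorphism $\varphi_n$.

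For $n'>n$, the distance $\|\varphi_{n'}-\varphi_n\|_\infty$ is at most the largest diameter of a loop of $\tilde\Gamma$ in generation $n$. This tends to $0$. The same argument applies to the inverses. The limit is the required homeomorphism. ∎

## 8. Further questions

**Question 1.** Our proof shows that the embedding is unique, but it gives no procedure for computing it. Is there a sequence of graphs, defined from the topology of the curve alone, whose harmonic embeddings converge to it?

**Question 2.** Does Theorem 1.3 remain true when each loop is remembered only as a set? Can the condition $\varphi(1)=1$ be removed from part 1?

**Question 3.** For $4<\kappa<8$, we do not expect ordinary chordal $\mathrm{SLE}_\kappa$ or non-nested $\mathrm{CLE}_\kappa$ to be determined by its topology, since the conformal structure can be deformed inside a complementary component. What is the conditional law of these objects given their topological type?

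**Question 4.** Theorem 6.1 uses no conformal invariance. Are the contour curves of the planar minimal spanning tree limit, or of the geodesic tree of a Liouville quantum gravity metric, regular in the sense of Definition 4.1?

## Notation

- $D$ is $\mathbb C$ or $\mathbb D$, and $|\cdot|$ applied to a set is Lebesgue measure.
- $\eta:I\to\overline D$ is a filling curve, and $\tau_z$ is the time at which it visits $z$.
- $\varphi$ and $\sigma$ are the homeomorphisms of space and time in (1.1).
- $X_s$ is the field on the circle of radius $e^{-s}$ (Section 3).
- $S_t(\eta,K)$ is the set of good scales, $Y_\eta(t,u)$ is the direction of travel, and $\mathcal M$ is the logarithmic mean (Section 4).
- $m_\lambda$ is the weighted sum of the two area clocks (Section 6).
- $I_W$ is the time interval of the room $W$ (Section 7).
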